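\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Wave breaking from small data]{Wave breaking from arbitrarily small data\\ in the Burgers--Hilbert equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Burgers--Hilbert equation has smooth, compactly supported initial data, arbitrarily small in $H^s$ for a fixed $s>3/2$, whose solutions break: they stay bounded while their slopes become unbounded in finite time. For data of size $\eps$ this takes a time of order $\eps^{-2}$, and no shorter order is possible. Small waves also break in the periodic setting, and when the Hilbert transform is replaced by its finite depth version.
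\end{abstract}

\maketitle

\section{Introduction}

In the simplest shallow water theory, that of $\p_tu+u\p_xu=0$, every localized wave \emph{breaks}: its slope becomes unbounded in finite time although the wave stays bounded. Whitham~\cite{Whitham} asked how much of this survives when dispersion is restored, and he introduced for the purpose the equations
\begin{equation}\label{E:whitham}
\p_tu+u\p_xu+c(D)\p_xu=0,
\end{equation}
where $c(\xi)$ is the phase speed at the wave number $\xi$. The question has two halves. Can a wave still break? And does dispersion protect the waves which are small and gently sloping?

The first half is well understood when the dispersion is weak. The early work is due to Seliger~\cite{Seliger}, Naumkin and Shishmar\"ev~\cite{NS}, and Constantin and Escher~\cite{CE}. Hur and Tao~\cite{HT1} treated fractional dispersion, and Hur~\cite{Hur} the dispersion of water waves. Hur and Tao~\cite{HT2} also proved breaking in a bidirectional model, whose nonlocal term is $\mathcal M\p_x$ with $\mathcal M=\tanh(D)/D$. Simpler proofs, wider classes of equations and descriptions of the singularity are found in \cite{SW,Yang,OP,BNR}.

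These theorems share one feature. The initial wave is so steep that it breaks before dispersion has had time to act. In \cite{HT2}, for example, the breaking time is close to $1/(-\inf u_0')$, its value without dispersion. They therefore leave the second half of the question untouched.

We take it up for the \emph{Burgers--Hilbert equation}
\begin{equation}\label{E:main}
\p_tu+u\p_xu=\cH u,\qquad \widehat{\cH u}(\xi)=-i\operatorname{sgn}(\xi)\widehat u(\xi),
\end{equation}
which is \eqref{E:whitham} with $c(\xi)=1/|\xi|$, and for its finite depth version
\begin{equation}\label{E:depth}
\p_tu+u\p_xu+\mathcal M\p_xu=0.
\end{equation}
Equation \eqref{E:main} models waves on a vorticity front \cite{BH,HMSZ}. Its linear waves oscillate with frequency one, so that a small wave is steepened and flattened in turn, and the two effects cancel to leading order. Hunter and Ifrim~\cite{HI} proved that data of size $\eps$ in $H^2$ give smooth solutions for a time of order $\eps^{-2}$, rather than $\eps^{-1}$; see \cite{HITW} for a second proof. There are smooth periodic traveling waves, which of course never break; see \cite{CCZ,CGP} for their stability and instability.

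In the other direction, large data develop singularities \cite{CCG}, and steep data break \cite{SW,Yang}. The computations in \cite{BH,HI} indicate that small waves become singular as well, at times of order $\eps^{-2}$. As far as we know, no singularity has been proved to arise from small data in any of the spaces $H^s$, $s>3/2$, where the equation is classically well-posed. We show that dispersion postpones breaking but does not prevent it.

\begin{theorem}[Wave breaking from small data]\label{thm:main}
There exist $s_0\in(3/2,2)$ and $C>0$ with the following property. For every sufficiently small $\eps>0$ there is $u_0\in C_c^\infty(\R)$ with
\[
\|u_0\|_{H^{s_0}(\R)}<\eps
\]
such that the solution of \eqref{E:main} with $u(\cdot,0)=u_0$ is smooth on an interval $[0,T)$, satisfies $|u|\le C\eps^{2/3}$ there, and
\[
\inf_{x\in\R}\p_xu(x,t)\to-\infty\qquad\text{as $t\to T-$}.
\]
The breaking time obeys
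\begin{equation}\label{E:T}
C^{-1}\eps^{-2}\le T\le C\eps^{-2}.
\end{equation}
The same holds for all data in $H^\infty(\R)$ which are sufficiently close to $u_0$ in $H^2(\R)$.
\end{theorem}

In particular, $u_0$, $u_0'$ and $\cH u_0'$ are uniformly small and have small H\"older norms, and the wave completes on the order of $\eps^{-2}$ oscillations before it breaks. The lower bound in \eqref{E:T} holds for all data of size $\eps$ (Theorem~\ref{thm:lower}). Thus the shortest lifespan over the $\eps$-ball of $H^s$ is of order exactly $\eps^{-2}$ when $3/2<s\le s_0$.

\begin{theorem}[Finite depth and periodic waves]\label{thm:other}
Equation \eqref{E:depth} on $\R$, and equation \eqref{E:main} on $\R/\mathbb Z$, have smooth data of arbitrarily small $H^{s_0}$ norm whose solutions break.
\end{theorem}

\begin{corollary}[Density]\label{cor:dense}
If $\phi\in H^\infty(\R)$ gives a solution of \eqref{E:main} for all $t\ge0$, then $\phi$ is a limit in $H^{s_0}(\R)$ of smooth data whose solutions break. Hence smooth data with finite lifespan are dense in $H^{s_0}(\R)$.
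\end{corollary}

We describe the mechanism. Follow one particle, and record the complex slope $Z=\p_x(u+i\cH u)$ as one approaches it from $x=+\infty$. The result is a plane curve, whose later parts belong to shorter length scales. Suppose that it is traversed slowly, over many dyadic scales. Then, in a frame rotating with frequency one, its tangent directions hardly change in time, and each arc is merely stretched by the square of the local compression of the fluid (Lemma~\ref{lem:frozen}). An exact identity shows that the mean rate of compression at a given scale is essentially twice the \emph{area} swept out by the curve up to that scale; see \eqref{E:A} and \eqref{E:G}.

We let the curve be a polygon which turns left by a right angle at each vertex, with about $\log(1/\eps)$ sides of rapidly decreasing length. Each side amplifies the next one until the latter is the longer, and each such stage is shorter than the one before. The last side brings neighboring particles close to collision. A very short and very small wave placed there is steepened within a fraction of a period, and it breaks.

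Several tools come from earlier work. Identity \eqref{E:f} is due to Castro, C\'ordoba and Gancedo~\cite{CCG}. The removal of quadratic terms goes back to \cite{HI,HITW}, and Lemma~\ref{lem:energy} is a variant of the modified energy of \cite{HITW}. Lemma~\ref{lem:break} is a steepness criterion in the spirit of \cite{CE,SW}. The use of profiles which vary slowly in $\log|x|$ is taken from Elgindi and Jeong~\cite{EJ} and Elgindi~\cite{Elgindi}. Singularities built from layers which amplify one another appear in the work of C\'ordoba, Mart\'inez-Zoroa and Zheng~\cite{CMZ}.

\subsection*{Remarks on other norms and other models}
Our $s_0$ is close to $3/2$, and our data, though smooth, are not small in $H^2$. We do not decide whether data which are small in $H^2$ can break.

The proof uses that all short waves oscillate with nearly the same frequency. In the Whitham equation and in the model of \cite{HT2} the frequency grows like $|\xi|^{1/2}$, and the argument does not apply. See \cite{KS} for computations and conjectures about small data in the Whitham equation and its relatives.

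\section{Local well-posedness and a priori estimates}\label{sec:local}

For $0<d\le\infty$ let $\cH_d$ have the symbol $-i\tanh(d\xi)$, so that $\cH_\infty=\cH$ and $\cH_1=-\mathcal M\p_x$. Consider
\begin{equation}\label{E:general}
\p_tu+u\p_xu=\nu(t)\cH_du,
\end{equation}
where $\nu$ is continuous. The operator on the right is skew-adjoint and commutes with $\p_x$, so the energy method \cite{Kato} gives the same conclusions as for $\nu=0$. A datum $u_0\in H^\infty$ has a unique smooth solution, forward and backward in time. Its $H^2$ norm at most doubles during a time depending only on $\|u_0\|_{H^2}$. It conserves the $L^2$ norm, depends continuously on $u_0$ in $H^2$, and continues as long as $\int\|\p_xu\|_{L^\infty}dt$ is finite.

Let $\cX$ consist of those $u$ with $u,\ xu,\ x^2\p_xu\in H^\infty$ and $\int u=0$. Since $\cH(x\phi)=x\cH\phi$ when $\int\phi=0$, we have $\cH\cX\subset\cX$. For $d=\infty$ the functions $w_1=xu$ and $w_2=x^2\p_xu$ solve
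\[
\p_tw_1+(\p_xu)w_1=\nu\cH w_1,\qquad
\p_tw_2+\p_x(uw_2)-2(\p_xu)w_1=\nu\cH w_2.
\]
The energy method therefore shows that the flow preserves $\cX$, and that
\begin{equation}\label{E:weights}
\|w_1\|_{L^2}+\|w_2\|_{L^2}\ \text{ grows at most by the factor }\ C\exp\Big(C\int\|\p_xu\|_{L^\infty}dt\Big).
\end{equation}

Now let $u$ be a smooth solution of \eqref{E:main}. Let $X(a,t)$ be the characteristic with $\p_tX=u(X,t)$ and $X(a,0)=a$, and put $J=\p_aX$ and $D_t=\p_t+u\p_x$. We write
\[
f=u+i\cH u,\qquad Z=\p_xf=P+iQ,
\]
so that $\p_tJ=PJ$. With the divided differences
\[
g[x,y]=\frac{g(y)-g(x)}{y-x},\qquad g[x,x,y]=\p_xg[x,y]=\frac{g[x,y]-g'(x)}{y-x},
\]
we set
\[
\cC=\frac1{2\pi}\int u[x,y]^2\,dy,\qquad \cA=-\p_x\cC,\qquad \cB=\frac3\pi\int u[x,x,y]^2\,dy.
\]

\begin{lemma}\label{lem:id}
We have
\begin{gather}
D_tf=-if+i\cC,\label{E:f}\\
D_tZ=-iZ-PZ-i\cA,\label{E:Z}\\
-\cA=PQ+\frac1\pi\,PV\!\int\frac{u[x,y]^2-P(x)^2}{y-x}\,dy,\label{E:A0}\\
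\p_x\cA=\Im(\overline Z\p_xZ)-\cB.\label{E:A}
\end{gather}
Along the characteristics, $G=J(1+Q)$ and $\zeta=e^{it}J^3\p_xZ$ satisfy
\begin{equation}\label{E:G}
\p_tG=-J\cA,\qquad \p_t\zeta=ie^{it}J^3\cB.
\end{equation}
\end{lemma}

The calculation is in Appendix~\ref{sec:app}. The next estimate is quadratic in the size of the slope.

\begin{lemma}[Modified energy]\label{lem:energy}
There is $a_0>0$ with the following property. Let $b(x,t)$ be real and $Y(x,t)$ complex, both smooth and bounded with their derivatives, and suppose that
\[
|Y|\le\mathsf a(t)\le a_0,\qquad
\mathsf a^2+|\p_xb-\Re Y|+|(\p_t+b\p_x)Y+iY|\le\mathsf c(t).
\]
If $\p_tw+b\p_xw+k(\p_xb)w=\cH w+g$, where $k=1$ or $3$, then there is $E(t)$ with $\frac12\|w\|_{L^2}^2\le E\le2\|w\|_{L^2}^2$ and
\[
\frac{dE}{dt}\le C\mathsf cE+2\int wg\,dx+C\mathsf a\|w\|_{L^2}\|g\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Let $W=w+i\cH w$. Calder\'on's commutator estimate \cite{Calderon} states that $\|[\cH,b]\p_xw\|_{L^2}\le C\|\p_xb\|_{L^\infty}\|w\|_{L^2}$. It gives
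\[
\|(\p_t+b\p_x)W+iW\|_{L^2}\le C(\mathsf a+\mathsf c)\|w\|_{L^2}+C\|g\|_{L^2}.
\]
The polynomial $\Pi=-\frac14\Im(\frac13YW^2+2Y|W|^2+\overline YW^2)$ has the derivative $(\Re Y)(\Re W)^2$ in the direction $(-iY,-iW)$. Hence
\[
\frac d{dt}\int\Pi\,dx=\int(\Re Y)w^2\,dx+O(\mathsf c\|w\|_{L^2}^2+\mathsf a\|w\|_{L^2}\|g\|_{L^2}).
\]
Since $\frac d{dt}\int w^2=(1-2k)\int(\p_xb)w^2+2\int wg$, we may take $E=\int(w^2+(2k-1)\Pi)\,dx$.
\end{proof}

As a first application we extend the bound of \cite{HI} below $H^2$.

\begin{theorem}[Lower bound on the lifespan]\label{thm:lower}
Let $3/2<s\le2$. If $u_0\in H^\infty(\R)$ and $\|u_0\|_{H^s}\le\eps$, with $\eps$ small, then the solution of \eqref{E:main} is smooth for $0\le t\le c\eps^{-2}$, where $c>0$ depends only on $s$.
\end{theorem}

\begin{proof}
Fix $s'\in(3/2,s)$. Splitting the integral in \eqref{E:A0} at $|y-x|=1$, we find that $\|\cA\|_{L^\infty}\le C\|u\|_{H^{s'}}^2$. Let $u^n$ be the solution whose datum is $u_0$ truncated to the frequencies $|\xi|\le2^n$. Suppose that $\|u^n\|_{H^{s'}}\le B\eps$ on $[0,t]$ for $0\le n\le n_0$, where $t\le(B\eps)^{-2}$. By \eqref{E:Z}, Lemma~\ref{lem:energy} applies with $b=u^n$, with $Y$ its complex slope, and with $\mathsf a=CB\eps$ and $\mathsf c=CB^2\eps^2$.

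We use it for $w=\p_x^2u^n$, where $k=3$ and $g=0$. We also use it for $w=u^{n+1}-u^n$, where $k=1$ and $g=-w\p_xw$, so that $\int wg=0$. It follows that
\[
\|u^n\|_{H^2}\le C2^{(2-s)n}\eps,\qquad \|u^{n+1}-u^n\|_{L^2}\le C2^{-sn}\eps,
\]
with $C$ independent of $B$ and $n_0$. Interpolating and summing, we get $\|u^n\|_{H^{s'}}\le C'\eps$. We choose $B=2C'$, argue by continuity, and let $n_0\to\infty$. Then $\|u\|_{H^{s'}}\le C'\eps$ for as long as $u$ exists and $t\le(B\eps)^{-2}$, and so $u$ exists throughout this interval.
\end{proof}

The last moments before breaking are covered by the following criterion, proved in Appendix~\ref{sec:app}.

\begin{lemma}[Steep waves break]\label{lem:break}
There is $c_0>0$ with the following property. Let $u$ solve \eqref{E:general} with $u_0\in H^\infty$, and put $\mu(t)=-\inf\p_xu(\cdot,t)$ and $\mu_0=\mu(0)$. Suppose that $0\le\nu\le\nu_0$ on $[0,2/\mu_0]$ and that
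\[
\mu_0\ge1,\qquad \sup u_0'\le2\mu_0,\qquad \nu_0\log(e+\|u_0\|_{H^2})\le c_0\mu_0.
\]
Then the lifespan is at most $2/\mu_0$, and $\mu\to\infty$ at its end. Until then $\mu'\ge\mu^2/2$, the quantity $\sup\p_xu-\mu$ does not increase, and
\[
\|u\|_{H^2}\le(\mu/\mu_0)^5\|u_0\|_{H^2},\qquad
\|u\|_{L^\infty}\le\|u_0\|_{L^\infty}+C\nu_0\|u_0\|_{L^2}^{2/3}.
\]
\end{lemma}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We use five small constants, chosen in the order
\[
p_0,\quad\delta,\quad h_0,\quad\gamma,\quad\eps,
\]
each sufficiently small in terms of those before it. A parameter $p\in[p_0^2,p_0]$ will be selected later. Until further notice, $C$ and $O(\cdot)$ involve absolute constants, while $\lesssim$ and $\approx$ allow dependence on $p_0$.

Let $N$ be the integer with $p_0^{N+1}<\eps^{2/3}\le p_0^N$, and put
\[
F_0=F_1=\eps,\qquad F_n=\eps p^{3n-4}\quad(n=2,3,\dots).
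\]
We extend $F_r$ to real $r$ by making $\log F_r$ affine between consecutive nonnegative integers, and by $F_r=\eps e^r$ for $r\le0$. Thus $|\p_r\log F_r|\lesssim1$. Fix $\varphi\in C_c^\infty(0,1)$ with $\varphi\ge0$ and $\int\varphi=1$, and let
\begin{equation}\label{E:data}
z(r)=\sum_{n=0}^Ni^nF_n\varphi(r-n),\qquad
U_0(x)=\Re\int\frac{e^{ix\xi}}{i\xi}z(r)\,dr,\quad\text{where }\xi=e^{r/\gamma}.
\end{equation}
The Fourier transform of $U_0$ is smooth and compactly supported away from the origin, so $U_0\in\cX$. Let $U$ be the solution of \eqref{E:main} with this datum. The symbols $X,J,Z,\cA,G,\zeta$ and so on refer to $U$.

To a label $a\ne0$ we assign the \emph{scale} $r=\gamma\log(1/|a|)$. A subscript $r$, as in $J_r$ or $Z_r$, means evaluation on the characteristic with $a=e^{-r/\gamma}$. The subscript $\infty$ means $a=0$.

\begin{lemma}\label{lem:data}
We have $|a\zeta(a,0)+\gamma z(r)|\lesssim\gamma^2F_r$ for all $a\ne0$. Moreover, $\|U_0\|_{H^s}\lesssim\eps$ if $2s-3\le\gamma$.
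\end{lemma}

The proof is in Appendix~\ref{sec:app}. We monitor the solution by means of
\[
\rho_r=F_rJ_r^{-2},\qquad \sigma_r=\int_{-\infty}^r\rho_{r'}\,dr',\qquad
I(t)=\sup_{r\in\R,\ 0\le t'\le t}\Big(\rho_r(t')+\int_0^{t'}\sigma_r\rho_r\,dt''\Big).
\]

\subsection*{The tangent directions are frozen}

\begin{lemma}\label{lem:frozen}
As long as $U$ exists and $I\le\gamma^{-1/4}$,
\begin{align}
|\p_rZ_r-e^{-it}J_r^{-2}z(r)|&\lesssim\gamma^{3/4}\rho_r,\label{E:chain1}\\
|\p_r\cA_r-\Im(\overline{Z_r}\p_rZ_r)|&\lesssim\gamma^{3/4}\sigma_r\rho_r.\label{E:chain2}
\end{align}
Moreover, $|Z|\lesssim\sigma_r$, $|\cA|\lesssim\sigma_r^2$ and $J\approx J_r$ at both labels $a=\pm e^{-r/\gamma}$.
\end{lemma}

We need an elementary fact, also proved in Appendix~\ref{sec:app}.

\begin{lemma}\label{lem:divided}
Let $\kappa$ be even and positive on $\R\setminus\{0\}$, with
\[
\kappa(y)\lesssim\kappa(x)\max(|y/x|,|x/y|)^{1/5}.
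\]
If $g\in C^2(\R)$ and $|xg''(x)|+|g'(x)-g'(-x)|\lesssim\kappa(x)$, then
\[
|g[x,x,y]|\lesssim\frac{\kappa(x)}{|x|}(1+|y/x|)^{-4/5}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:frozen}]
By Lemma~\ref{lem:data}, $|a\zeta(a,0)|\le C_0\gamma F_r$ with $1\le C_0\lesssim1$. We assume that, for all $a\ne0$,
\begin{equation}\label{E:boot}
|a\zeta|\le2C_0\gamma F_r,\qquad
|a\p_a\log J|+\Big|\log\frac{J(a,t)}{J(-a,t)}\Big|\le\frac1{100},
\end{equation}
and we improve both bounds. The continuity argument is legitimate: $U(t)\in\cX$ makes $(1+a^2)\zeta$ bounded, locally uniformly in time, so that $a\zeta/F_r$ and $a\p_a\log J$ tend to zero as $a\to0$ and as $|a|\to\infty$.

\emph{Step 1: bounds at a fixed time.} We measure $x$ from $X(0,t)$. By \eqref{E:boot}, $|x|\approx|a|J$, and the labels $\pm a$ lie at comparable distances from the origin. Regard $\beta=\gamma\rho$ and $\sigma$ as functions of $x>0$, and extend them evenly. Then
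\[
|x\p_xZ|\lesssim\beta(x),\quad
\beta(y)\le\beta(x)\max(|y/x|,|x/y|)^{1/10},\quad
\sigma(x)\approx\int_{|x|}^\infty\beta(y)\frac{dy}y.
\]
It follows that $\beta\lesssim\sigma$ and that
\begin{equation}\label{E:Zbound}
|Z(y)|\lesssim\sigma(y)\lesssim\sigma(x)\max(1,|x/y|)^{1/10},\qquad |f[x,y]|\lesssim\sigma(x)
\end{equation}
for all nonzero $x$ and $y$. The last bound is obtained by averaging $Z$ between $x$ and $y$.

The functions $Z$ and $x\p_xZ$ belong to $H^\infty(\R)$ and have no negative frequencies. Thus $Z$ extends holomorphically to $\Im\omega>0$, where $\omega Z'(\omega)$ is the Poisson integral of $x\p_xZ$. The Poisson integral of $|y|^{\pm1/10}$ is at most $C|\omega|^{\pm1/10}$. Hence $|\omega Z'(\omega)|\lesssim\beta(|\omega|)$, and integration along a semicircle gives $|Z(x)-Z(-x)|\lesssim\beta(x)$. Lemma~\ref{lem:divided} and \eqref{E:A} now yield
\begin{equation}\label{E:fxxy}
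|f[x,x,y]|\lesssim\frac{\beta(x)}{|x|}(1+|y/x|)^{-4/5},\qquad
\cB\lesssim\frac{\beta^2}{|x|},\qquad |x\p_x\cA|\lesssim\sigma\beta.
\end{equation}
Integrating the last bound from infinity, we get $|\cA|\lesssim\sigma^2$.

We claim that
\begin{equation}\label{E:kink}
|\cA(x)-\cA(-x)|\lesssim\sigma\beta.
\end{equation}
The term $PQ$ in \eqref{E:A0} satisfies this bound. The integrand there equals $(U[x,y]+P)U[x,x,y]$, so the range $|y|\le2|x|$ contributes $\lesssim\sigma\beta$. For $|y|>2|x|$ we use $U[x,y]-U[0,y]=(x/y)(U[x,y]-U[0,x])$, \eqref{E:Zbound} and \eqref{E:fxxy} to find that
\[
\Big|\frac{U[x,y]^2-P(x)^2}{y-x}-\frac{U[0,y]^2-P(x)^2}{y}\Big|\lesssim\sigma(x)\beta(x)\frac{|x|^{4/5}}{|y|^{9/5}}.
\]
The integral in \eqref{E:A0} therefore differs by $\lesssim\sigma\beta$ from $\int_{|y|>2|x|}U[0,y]^2\,dy/y$, which is even in $x$. This proves \eqref{E:kink}. Lemma~\ref{lem:divided}, with $\kappa=\sigma\beta$, then gives
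\begin{equation}\label{E:Cxxy}
|\cC[x,x,y]|\lesssim\frac{\sigma(x)\beta(x)}{|x|}(1+|y/x|)^{-4/5}.
\end{equation}

\emph{Step 2: integration by parts in time.} Let $x$ and $y$ move along characteristics, and put $\psi=e^{it}f[x,x,y]$. By \eqref{E:f},
\[
e^{-it}\frac{d\psi}{dt}=i\cC[x,x,y]-(P(x)+U[x,y])f[x,x,y]-U[x,x,y]f[x,y].
\]
So $d\psi/dt$ obeys the bound in \eqref{E:Cxxy}. Since $U[x,x,y]=\Re(e^{-it}\psi)$, the second equation in \eqref{E:G} reads
\[
\p_t\zeta=\frac{3J^3}{4\pi}\int\big(e^{-it}\psi^2+2e^{it}|\psi|^2+e^{3it}\overline\psi{}^2\big)\,dy
=:\sum_{k=-1,1,3}e^{ikt}\Psi_k.
\]
The time derivative of $dy$ is $P(y)\,dy$, which is controlled by \eqref{E:Zbound}. Also $J^3\beta/|x|\approx\gamma F_r/|a|$. Therefore
\[
|a\Psi_k|\lesssim\gamma F_r\beta,\qquad |a\p_t\Psi_k|\lesssim\gamma F_r\sigma\beta.
\]
None of the three frequencies $k$ vanishes, and an integration by parts gives
\begin{equation}\label{E:zeta}
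|a\zeta(a,t)-a\zeta(a,0)|\lesssim\gamma^2F_rI(t).
\end{equation}

Next, $\p_t(a\p_a\log J)=\Re(e^{-it}aJ^{-2}\zeta)$. The factor $aJ^{-2}\zeta$ is $\lesssim\beta$, and its time derivative is $\lesssim\sigma\beta$. Similarly, $\p_t\log(J(a,t)/J(-a,t))=\Re\Delta Z$, where $\Delta$ is the difference between the labels $a$ and $-a$. Here $e^{it}\Delta Z$ is $\lesssim\beta$, and its time derivative is $\lesssim\sigma\beta$, by \eqref{E:Z}, \eqref{E:fxxy} and \eqref{E:kink}. Integrating by parts again, we obtain
\begin{equation}\label{E:distortion}
|a\p_a\log J|+\Big|\log\frac{J(a,t)}{J(-a,t)}\Big|\lesssim\gamma I(t).
\end{equation}
Since $\gamma I\le\gamma^{3/4}$, the estimates \eqref{E:zeta} and \eqref{E:distortion} improve \eqref{E:boot}.

\emph{Step 3: conclusion.} We have $\p_rZ_r=-e^{-it}J_r^{-2}a\zeta/\gamma$, so \eqref{E:chain1} follows from \eqref{E:zeta} and Lemma~\ref{lem:data}. By \eqref{E:A} and \eqref{E:fxxy}, the left side of \eqref{E:chain2} equals $aJ\cB/\gamma\lesssim\gamma\rho_r^2$. Finally, \eqref{E:distortion} gives $|\p_r\log\rho_r|\lesssim\gamma^{-1/4}$, whence $\rho_r\lesssim\gamma^{-1/4}\sigma_r$.
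\end{proof}

\subsection*{Equations for the sides}
The $n$th side of the polygon corresponds to $n\le r\le n+1$. For integers $n\ge0$ put
\[
L_n=\frac{F_n}{G_nG_{n+1}},\qquad S_n=L_0+\dots+L_n,\qquad
j_n=p^{\max(2-n,0)}\frac{G_{n+1}}{G_n}.
\]
The powers of $p$ are chosen so that
\begin{equation}\label{E:ratio}
\frac{L_{n+1}}{L_n}=\frac{p^3}{j_nj_{n+1}}\qquad\text{for all $n\ge0$}.
\end{equation}
Initially $G=1+O(\eps)$. Let $\chi_n=1$ for $n\le N$ and $\chi_n=0$ otherwise.

\begin{lemma}\label{lem:sides}
Let $1\le M\le\infty$. Suppose that $U$ exists on $[0,t]$ and that, on this interval,
\begin{equation}\label{E:hyp}
t\le p^{-3}\eps^{-2},\quad I\le\gamma^{-1/4},\quad
S_n\le\delta^{1/2},\quad\int_0^tL_nS_n\,dt'\le p^{-3}\qquad(n<M).
\end{equation}
Then, for $n<M$,
\begin{gather}
\Big|\frac d{dt}\log j_n+\chi_nL_n(L_{n-1}-L_{n-3}+L_{n-5}-\cdots)\Big|\le p^3L_nS_n,\label{E:ode}\\
\Big|Z_{n+1}-e^{-it}\sum_{m\le n}\chi_mi^mL_m\Big|\le p^3S_n,\qquad
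\Big|\int_n^{n+1}J_r^{-2}|z|\,dr-\chi_nL_n\Big|\le p^3L_n,\label{E:vertex}
\end{gather}
where terms with negative indices are omitted. Moreover, $\rho_r\lesssim L_n$ and $\sigma_r\lesssim S_n$ for $n\le r\le n+1$. For $r\le0$ we have $\rho_r\le2F_r$, $|\log G_r|\le p^3$ and $|\p_t\log G_r|\le\eps^2$.
\end{lemma}

\begin{proof}
Let $C_1=\exp(8p^{-3})$. We assume, and shall improve, the bounds
\[
\tfrac12F_r\le\rho_r\le2F_r\quad(r\le0),\qquad \rho_r\le C_1L_n\quad(n\le r\le n+1,\ n<M).
\]
They imply $\eps\lesssim L_0$, and hence $\sigma_r\lesssim S_n\le\delta^{1/2}$ for $r\le n+1$. In this proof $o(1)$ tends to zero with $\delta$, $\gamma$ and $\eps$, uniformly in $n,r,t$. Thus $G_r=(1+o(1))J_r>0$.

For $r\le0$ we have $z=0$, so $|\cA_r|\lesssim\gamma^{3/4}\eps^2$ by Lemma~\ref{lem:frozen}. By \eqref{E:G}, $\p_t\log G_r=o(1)\eps^2$ and $\log G_r=o(1)$. This settles the range $r\le0$.

For $n\le r\le n+1$ let $\ell_n(r)=\int_n^rG_{r'}^{-2}|z|\,dr'$, and write $\ell_n=\ell_n(n+1)\lesssim L_n$. By \eqref{E:chain1},
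\begin{align*}
e^{it}\p_rZ_r&=i^n\ell_n'(r)+o(1)L_n,\\
e^{it}Z_r&=\sum_{m<n}i^m\ell_m+i^n\ell_n(r)+o(1)S_n.
\end{align*}
By \eqref{E:chain2}, therefore,
\[
\cA_r-\cA_n=d_n\ell_n(r)+o(1)L_nS_n,\qquad\text{where}\quad d_n=\ell_{n-1}-\ell_{n-3}+\cdots.
\]
Now $\p_t\log G=-\cA/(1+Q)$, and $|\cA_n||Q_r-Q_n|\lesssim S_n^2L_n$. Hence
\begin{equation}\label{E:Gr}
\p_t\log(G_r/G_n)=-d_n\ell_n(r)+o(1)L_nS_n.
\end{equation}
Let $n\le N$. We differentiate $G_n^2\ell_n=\int_n^{n+1}(G_r/G_n)^{-2}|z|\,dr$ and use $\int2\ell_n(r)\ell_n'(r)\,dr=\ell_n^2$ to get
\[
\p_t\log(G_n^2\ell_n)=d_n\ell_n+o(1)L_nS_n.
\]
Adding \eqref{E:Gr} at $r=n+1$, we see that $\p_t\log(G_nG_{n+1}\ell_n)=o(1)L_nS_n$. By \eqref{E:hyp}, then, $\ell_n=(1+o(1))L_n$. For $n>N$ we have $\ell_n=0$. This proves \eqref{E:ode} and \eqref{E:vertex}.

Finally, \eqref{E:Gr} now gives $|\log(G_r/G_n)|\le2p^{-3}$. Since $F_r\le F_n$, it follows that $\rho_r\le2\exp(6p^{-3})L_n$, which improves the assumed bound.
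\end{proof}

When $M=\infty$, the conclusions imply that $I\lesssim1$ and $\|\p_xU\|_{L^\infty}\lesssim1$. So $U$ continues, and the condition on $I$ persists, for as long as the other conditions in \eqref{E:hyp} hold.

\subsection*{The cascade}
Let $t_1=0$, and for $n\ge2$ let $t_n$ be the first time at which $j_n=p$. We call $[t_n,t_{n+1}]$ the $n$th \emph{stage}.

\begin{lemma}\label{lem:stage}
Let $1\le n<N$. Suppose that $t_1,\dots,t_n$ exist and that $L_{m-1}(t_m)\le2\delta$ for $m\le n$. Then $U$ exists until $t_{n+1}$, and \eqref{E:hyp} holds up to that time with $M=\infty$. During the $n$th stage, $j_{n+1}'<0$ and
\begin{equation}\label{E:box}
\begin{aligned}
&\tfrac14p^2\le j_m\le4p^2\quad(m<n),&\qquad&\tfrac14p^2\le j_n\le2p,\\
&p\le j_{n+1}\le2,&&\tfrac12\le j_m\le2\quad(m>n+1).
\end{aligned}
\end{equation}
Moreover, $k_n:=j_n(t_{n+1})/p^2$ lies in $[1/3,3]$, and
\begin{equation}\label{E:var}
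\int_{t_n}^{t_{n+1}}L_{n-1}^2\,dt\le10,\qquad
\int_{t_n}^{t_{n+1}}\Big|\frac{j_m'}{j_m}\Big|\,dt\le Cp\,2^{-|m-n|}\quad(m\ne n,n+1).
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $n$, with $k_0=j_0(0)/p^2=1+O(\eps)$. Consider the longest interval starting at $t_n$ on which \eqref{E:box} and \eqref{E:hyp} hold. There, \eqref{E:ratio} gives
\begin{equation}\label{E:sizes}
\begin{gathered}
\frac p{16}\le\frac{L_{m-1}}{L_m}\le16p\quad(1\le m<n),\qquad
\frac18\le\frac{L_n}{L_{n-1}}\le\frac{16}p,\\
\frac{L_{n+1}}{L_n}\le4,\qquad\frac{L_{m+1}}{L_m}\le2p^2\quad(m>n).
\end{gathered}
\end{equation}
Inserting these bounds in \eqref{E:ode}, we find that
\begin{gather}
j_n'=-(1+O(p))j_nL_nL_{n-1},\qquad j_{n+1}'=-(1+O(p))j_{n+1}L_{n+1}L_n,\label{E:active}\\
|j_m'/j_m|\le CpL_m^2\le Cp\,2^{m-n}L_{n-1}^2\qquad(m<n),\label{E:outer}\\
|j_m'/j_m|\le CL_mL_n\le Cp\,2^{n-m}|j_{n+1}'|\qquad(m>n+1).\notag
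\end{gather}
Since $j_nL_n=p^3L_{n-1}/j_{n-1}$, we have $-j_n'\ge pL_{n-1}^2/5$. This proves \eqref{E:var} on the interval under consideration. The constants come from \eqref{E:box} alone, so they do not grow with $n$.

We sum \eqref{E:var} over the stages so far. It shows that $j_m=(1+O(p))k_mp^2$ for $m<n$, that $j_m=1+O(p)$ for $m>n+1$, and that $j_{n+1}(t_n)=1+O(p)$. It also shows that $L_0=(1+O(p))\eps$, and that $L_{n-1}$ changes by a factor $1+O(p)$ during the stage. By \eqref{E:sizes},
\begin{equation}\label{E:L}
\tfrac12\eps(16p)^{1-n}\le L_{n-1}\le2\eps(16/p)^{n-1}.
\end{equation}
The total time elapsed is therefore at most $C\eps^{-2}$. Furthermore, $L_m\le Cp^{-1}2^{-|m-n|}L_{n-1}$ for all $m$. Hence $S_m\le C\delta/p$ and $\int_0^tL_mS_m\le Cp^{-2}$, so that \eqref{E:hyp} holds with room to spare.

By \eqref{E:active} and \eqref{E:ratio},
\[
\frac{dj_{n+1}}{dj_n}=(1+O(p))\frac{p^4}{k_{n-1}j_n^3}.
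\]
We integrate, using $j_n(t_n)=(1+O(\eps))p$, and obtain
\begin{equation}\label{E:recursion}
1-j_{n+1}+O(p)=(1+O(p))\frac{p^4}{2k_{n-1}j_n^2}.
\end{equation}
In particular $j_n^2\ge p^4/7$. The only way to leave \eqref{E:box} is thus through $j_{n+1}=p$, and this happens in finite time. At that time \eqref{E:recursion} gives $k_n^2=(1+O(p))/(2k_{n-1})$, whence $k_n\in[1/3,3]$.
\end{proof}

\subsection*{Choice of $p$}
For a given $p$, we apply Lemma~\ref{lem:stage} repeatedly, and we stop at the first $n$ such that $L_{n-1}(t_n)>\delta$ or $n=N$. Let $\Theta(p)=\min(\delta,L_{n-1}(t_n))$ for this $n$. The datum depends continuously on $p$, and the crossings which define $t_2,\dots,t_n$ are transversal. So these times, and the numbers $L_{m-1}(t_m)$, depend continuously on $p$. By \eqref{E:sizes}, these numbers increase with $m$. It follows that $\Theta$ is continuous.

We may assume that $16\le p_0^{-1/4}$. For $p=p_0$ the upper bound in \eqref{E:L} is at most $2\eps^{1/6}$ for all $n\le N$, so $\Theta(p_0)<\delta$. For $p=p_0^2$ and $n=N$ the lower bound is $\gtrsim\eps^{-1/6}$, so $\Theta(p_0^2)=\delta$. We fix the largest $p$ with $\Theta(p)=\delta$. A strict inequality $L_{n-1}(t_n)>\delta$ would persist for slightly larger $p$. Therefore $t_N$ exists and
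\[
L_{N-1}(t_N)=\delta.
\]

During the $n$th stage $\sigma_\infty\lesssim L_{n-1}$. By \eqref{E:var} and \eqref{E:L}, then,
\begin{equation}\label{E:slow1}
t_N\le C\eps^{-2},\qquad \sup_{[0,t_N]}\sigma_\infty\lesssim\delta,\qquad
\int_0^{t_N}\sigma_\infty^2\,dt\lesssim N\lesssim\log(1/\eps).
\end{equation}
Moreover, \eqref{E:var} gives $G_\infty/G_{n+2}=1+O(p)$ during this stage, so $J_\infty^{-2}\approx L_{n-1}/F_{n-1}$. The stage thus contributes $\lesssim1/(F_{n-1}L_{n-1}(t_n))$ to $\int J_\infty^{-2}dt$. By \eqref{E:sizes}, these bounds at least double from each stage to the next when $n\ge2$. Consequently
\begin{equation}\label{E:slow2}
\int_0^{t_N}J_\infty^{-2}\,dt\lesssim\delta^{-2}J_\infty(t_N)^{-2},\qquad
J_\infty(t_N)^2\approx F_{N-1}/\delta\lesssim\eps^3/\delta.
\end{equation}

\subsection*{The last side}
Put $\theta=t-N\pi/2$, $\Lambda_r=\int_N^rJ_{r'}^{-2}|z|\,dr'$ and $\Lambda=\Lambda_\infty$, and let
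\[
q(t)=1+(J_N^2\Lambda)(t_N)\int_{t_N}^tJ_N^{-2}\cos\theta\,dt'.
\]

\begin{lemma}\label{lem:last}
The solution $U$ exists until the first time $t^*$ at which $q=h_0^{25}$, and $t^*\le t_N+7\delta^{-2}$. On $[t_N,t^*]$ the quantities $I$ and $\sigma_\infty$ are bounded in terms of $p_0,\delta,h_0$, and
\begin{gather}
q'=\alpha(t)\cos\theta\quad\text{with}\quad\delta/5\le\alpha\le5\delta,\qquad q(t+2\pi)\le q(t)-\delta^2,\label{E:q}\\
\tfrac12q(t)\le J_\infty(t)/J_\infty(t_N)\le2q(t).\label{E:Jq}
\end{gather}
The last inequality in \eqref{E:q} is asserted when $t+2\pi\le t^*$.
\end{lemma}

\begin{proof}
We work on the longest interval starting at $t_N$ on which
\[
t\le t_N+7\delta^{-2},\qquad q\ge h_0^{25},\qquad I\le\gamma^{-1/4},\qquad \sigma_\infty\le\gamma^{-1/4}.
\]

Consider first $r\le N$. As long as $p^2/4\le j_m\le4p^2$ for $m<N$ and $L_{N-1}\le2\delta$, Lemma~\ref{lem:sides} applies with $M=N$, and \eqref{E:outer} holds with $n=N$. It shows that $\log j_m$ changes by at most $Cp\,2^{m-N}$, so these conditions persist. Thus $L_{N-1}=(1+O(p))\delta$ and $|\p_t\log G_N|\le Cp\delta^2$. By \eqref{E:vertex}, $Z_N=-ie^{-i\theta}\delta(1+O(p))$, and hence
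\[
J_N^{-2}=G_N^{-2}(1+Q_N)^2=G_N^{-2}(1-2\delta\cos\theta+O(p\delta)).
\]
Also, $\Lambda(t_N)=(1+O(p))\delta/k_{N-1}$ by \eqref{E:vertex} and \eqref{E:ratio}. The bounds on $\alpha$ follow. Integration over a period gives
\[
q(t+2\pi)-q(t)=-2\pi\delta\Lambda(t_N)(1+O(p))\le-\delta^2.
\]
This proves \eqref{E:q}. In particular $q\le2$.

Now let $r\ge N$. By \eqref{E:chain1},
\[
P_r=P_N+\Lambda_r\cos\theta+o(1),
\]
where $o(1)$ now tends to zero with $\gamma$, uniformly in $r,t,\eps$. Since $\p_tJ=PJ$, we obtain $\p_t\log(J_N^2\Lambda)=-\Lambda\cos\theta+o(1)$. Therefore
\[
\frac d{dt}\frac1{J_N^2\Lambda}=\frac{\cos\theta}{J_N^2}+\frac{o(1)}{J_N^2\Lambda},\qquad
\frac d{dt}\log(J_\infty J_N\Lambda)=o(1).
\]
The first equation gives $(J_N^2\Lambda)(t_N)/(J_N^2\Lambda)(t)=q(t)+o(1)$. The second then gives \eqref{E:Jq}, because $J_N$ changes by a factor $1+O(p)$.

It follows also that $|P_r|\le Ch_0^{-25}$ for $r\ge N$. So $\rho_r(t)/\rho_r(t_N)$ is bounded in terms of $\delta$ and $h_0$ for these $r$. Hence $I$ and $\sigma_\infty$ are bounded independently of $\gamma$, and $U$ continues. By \eqref{E:q}, the interval must end with $q=h_0^{25}$.
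\end{proof}

Let $T_h$ be the first time at which $q=h$. We claim that, for $h=h_0$ or for $h=h_0^5$, the function $q$ is decreasing on $[T_h,T_{h^5}]$. Suppose that this fails for $h_0$. Then $q$ has a local minimum before $T_{h_0^5}$, with value at most $h_0$. By \eqref{E:q}, it next increases for half a period and then decreases, and a full period would take it below $h_0-\delta^2<0$. So it falls from $h_0^5$ to $h_0^{25}$ without interruption, which proves the claim.

Fix such an $h$, and put $t_a=T_{h^2}$ and $t_b=T_{h^5}$. In the next two displays $c$ and $C$ depend only on $p_0$ and $\delta$. Since $|q'|\ge\delta|\cos\theta|/5$, we have $t_b-T_h\le Ch^{1/2}$. We also have $|q'|\le1$ and $t_a-t_N\ge1$. Together with \eqref{E:slow2} and \eqref{E:Jq}, these facts give
\begin{equation}\label{E:peak1}
c\le J_\infty(t_N)^2\int_0^{t_a}J_\infty^{-2}\,dt\le Ch^{-7/2},\qquad
J_\infty(t_N)^2\int_{t_a}^{t_b}J_\infty^{-2}\,dt\ge ch^{-5},
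\end{equation}
and
\begin{equation}\label{E:peak2}
J_\infty(t)^2\le Ch^4J_\infty(t_N)^2\qquad\text{for $t_a\le t\le t_b$}.
\end{equation}

\subsection*{A short wave}
Fix an odd function $\Phi\in C_c^\infty(\R)$ with $\min\Phi'=-1$ and $\max\Phi'\le1$. Let $\tau_0>0$ be the local existence time which Section~\ref{sec:local} provides for $\Phi$. Introduce the new time
\[
\tau(t)=A\int_0^tJ_\infty^{-2}\,dt',\qquad\text{with $A$ chosen so that $\tau(t_a)=\tau_0$},
\]
and let $V(y,\tau)$ solve
\begin{equation}\label{E:V}
\p_\tau V+V\p_yV=\nu\cH V,\qquad \nu=\frac{dt}{d\tau}=\frac{J_\infty^2}A,\qquad V(\cdot,\tau_0)=\Phi.
\end{equation}
It exists and is bounded in $H^2$ for $0\le\tau\le\tau_0$. By \eqref{E:slow2}, \eqref{E:peak1} and \eqref{E:peak2}, with constants depending only on $p_0$ and $\delta$,
\[
A\le C\eps^3,\qquad \tau(t_b)-\tau_0\ge ch^{-3/2},\qquad \nu\le Ch^{1/2}\quad\text{on $[\tau_0,\tau(t_b)]$}.
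\]
For $h_0$ small, Lemma~\ref{lem:break} applies to $V$ from the time $\tau_0$. So $V$ breaks before $\tau(t_b)$. Let $t_c\in(t_a,t_b)$ be the time at which $\inf\p_yV=-1/\eps$.

From now on $C$ may depend on $p_0,\delta,h_0,\gamma$, but not on $\eps$. By Lemma~\ref{lem:break} and \eqref{E:weights}, up to the time $\tau(t_c)$,
\begin{equation}\label{E:Vbounds}
\int\|\p_yV\|_{L^\infty}d\tau\le C\log(1/\eps),\qquad
\|V\|_{H^2}+\|yV\|_{L^2}+\|y^2\p_yV\|_{L^2}\le\eps^{-C}.
\end{equation}

We need similar bounds for $U$ on $[0,t_c]$. By \eqref{E:Z} and Lemma~\ref{lem:frozen}, Lemma~\ref{lem:energy} applies on $[0,t_N]$ with $b=U$, $Y=Z$ and $\mathsf c=C\sigma_\infty^2$. Here $|Z|\le a_0$ because $\delta$ is small. On $[t_N,t_c]$ it applies with $Y=0$ and $\mathsf c=C$. Since $\|U_0\|_{H^2}\le\eps^{-C}$, \eqref{E:slow1} gives $\|U\|_{H^2}\le\eps^{-C}$. Likewise $\eps^C\le J\le\eps^{-C}$ for all labels, by \eqref{E:G} before $t_N$ and by $\p_tJ=PJ$ afterwards. Minkowski's inequality gives $\cB\le C\|\p_x^2U\|_{L^2}^2$, and the equation for $\zeta$ then yields
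\begin{equation}\label{E:Ubounds}
\|\p_xZ\|_{L^\infty}\le\eps^{-C}.
\end{equation}

Let $\lambda=\eps^{-K}$, where $K$ is large. The constants in the following stability argument do not depend on $K$. Put $x'=x-X(0,t)$ and
\[
v(x,t)=\frac A{\lambda J_\infty}V\Big(\frac{\lambda x'}{J_\infty},\tau(t)\Big).
\]
Let $U^{\rm lin}$ be the first order Taylor polynomial of $U$ at $x'=0$. Then \eqref{E:V} says that $\p_tv+\p_x(U^{\rm lin}v)+v\p_xv=\cH v$. So $U+v$ solves \eqref{E:main} up to the error $R=\p_x((U-U^{\rm lin})v)$. Note that $\p_xv=\tau'\p_yV$. By \eqref{E:Vbounds} and \eqref{E:Ubounds},
\begin{gather*}
\int_0^{t_c}\|\p_xv\|_{L^\infty}dt\le C\log(1/\eps),\\
\lambda\|v\|_{L^\infty}+\lambda^{-1/2}\|\p_x^2v\|_{L^2}+\lambda^{5/2}\|R\|_{L^2}\le\eps^{-C}.
\end{gather*}

Let $u$ be the solution of \eqref{E:main} with the datum $u_0=U_0+v(\cdot,0)$, and put $w=u-U-v$. We claim that $u$ exists on $[0,t_c]$ and that
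\begin{equation}\label{E:w}
\|w\|_{W^{1,\infty}}\le\lambda^{-1/8}.
\end{equation}
Assume \eqref{E:w} up to some time. We apply Lemma~\ref{lem:energy} to $w$, with $b=U+v$, $k=1$ and $g=-w\p_xw-R$. We also apply it to $\p_x^2u$, with $b=u$, $k=3$ and $g=0$. In both cases we take $Y=Z$ before $t_N$ and $Y=0$ afterwards. Then $\mathsf c$ exceeds its value for $b=U$ by at most $\|\p_xv\|_{L^\infty}+\eps^{-C}\lambda^{-1/8}$, so $\int\mathsf c\,dt\le C\log(1/\eps)$ if $K$ is large. Gronwall's inequality gives
\[
\|w\|_{L^2}\le\eps^{-C}\lambda^{-5/2},\qquad \|u\|_{H^2}+\|w\|_{H^2}\le\eps^{-C}\lambda^{1/2}.
\]
Hence $\|w\|_{W^{1,\infty}}\le C\|w\|_{L^2}^{1/4}\|w\|_{H^2}^{3/4}\le\eps^{-C}\lambda^{-1/4}$. This improves \eqref{E:w} if $K$ is large, and the claim follows. We fix such a $K$.

\subsection*{Proof of Theorem~\ref{thm:main}}
Set
\[
s_0=\frac32+\min\Big(\frac\gamma2,\frac1{10K}\Big).
\]
Since $\|v(\cdot,0)\|_{H^{s_0}}\le CA\lambda^{s_0-3/2}\le\eps$, Lemma~\ref{lem:data} gives $\|u_0\|_{H^{s_0}}\le C\eps$.

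At the time $t_c$ we have $\tau'\ge1$, so that $-\inf\p_xv\ge1/\eps$. Also $\sup\p_xv\le-\inf\p_xv$ by Lemma~\ref{lem:break}, and $\|\p_x(U+w)\|_{L^\infty}\le C$. Thus $\mu=-\inf\p_xu(\cdot,t_c)$ satisfies
\[
\mu\ge\frac1{2\eps},\qquad \sup\p_xu(\cdot,t_c)\le\frac32\mu,\qquad
\log(e+\|u(\cdot,t_c)\|_{H^2})\le C\log(1/\eps).
\]
Lemma~\ref{lem:break} applies with $\nu=1$, and $u$ breaks at a time $T\le t_c+4\eps\le C\eps^{-2}$. Before $t_c$ we have $\|U\|_{L^\infty}\le C\|U\|_{L^2}^{2/3}\|\p_xU\|_{L^\infty}^{1/3}\le C\eps^{2/3}$, and $v$ and $w$ are smaller. After $t_c$, the bound $|u|\le C\eps^{2/3}$ follows from Lemma~\ref{lem:break}.

The hypotheses of that lemma hold at $t_c$ with room to spare. By continuous dependence they hold for all smooth data near $u_0$ in $H^2$, and some of these have compact support. It remains to replace $\eps$ by a fixed small multiple of itself, and to use Theorem~\ref{thm:lower} for the lower bound in \eqref{E:T}.\qed

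\subsection*{Proof of Theorem~\ref{thm:other}}
Let $d=\lambda^5$, and let $u$ solve $\p_tu+u\p_xu=\cH_du$ with the datum $u_0=U_0+v(\cdot,0)$. We have
\[
|\widehat u(\xi,t)|\le\|u_0\|_{L^1}+t|\xi|\|u_0\|_{L^2}^2,
\]
and the symbol of $\cH_d-\cH$ is bounded by $2e^{-2d|\xi|}$. Hence
\[
\|(\cH_d-\cH)u\|_{H^2}\le\eps^{-C}d^{-1/2}=\eps^{-C}\lambda^{-5/2}.
\]
We include this term in $g$ in the proof of \eqref{E:w}, taking $K$ large enough to cover this case and the next one. Lemma~\ref{lem:break} then shows that $u$ breaks. The function $d^{-1}u(dx,t)$ solves \eqref{E:depth}, and its datum has $H^{s_0}$ norm at most $Cd^{s_0-3/2}\eps\le C\eps^{1/2}$.

For the periodic problem we work on $\R/d\mathbb Z$. Let $\chi$ be a cutoff at the scale $d$, equal to one for $|x|\le d/8$ and supported in $|x|\le d/4$. We replace $U+v$ by $\chi(U+v)$, and $Z$ by $\chi Z$. This changes $\mathsf c$ by at most $\eps^{-C}/d$. Since $\frac d{dt}\|xU\|_{L^2}^2=\frac43\int xU^3$, we have
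\[
\|x(U+v)\|_{L^2}=\|x\cH(U+v)\|_{L^2}\le\eps^{-C},\qquad \|U+v\|_{L^1}\le\eps^{-C}.
\]
The periodic kernel $d^{-1}\cot(\pi x/d)$ differs from $1/(\pi x)$ by $O(1/d)$ for $|x|\le3d/4$. So the new error is again at most $\eps^{-C}\lambda^{-5/2}$ in $L^2$.

Lemmas~\ref{lem:energy} and~\ref{lem:break} hold on this circle with constants independent of $d$, with one change: $\cH^2w$ differs from $-w$ by the mean of $w$. The mean of $\p_x^2u$ vanishes. The mean of $u-\chi(U+v)$, as a constant function, has $L^2$ norm at most $\eps^{-C}d^{-1/2}$, and it enters the proof of Lemma~\ref{lem:energy} in the same way as $g$. The periodic solution with the datum $\chi u_0$ therefore breaks, and we rescale as before.\qed

\subsection*{Proof of Corollary~\ref{cor:dense}}
Let $\phi(t)$ be the global solution, and let $u$ be a solution constructed for Theorem~\ref{thm:main}. As $t\to T-$ we have $\mu\to\infty$, $\sup\p_xu\le\mu+C$ and $\|u\|_{H^2}\le C\mu^5$, where $C$ now depends on $u$. So we may fix $t'<T$ such that $\phi(t')+u(\cdot-x_0,t')$ satisfies the hypotheses of Lemma~\ref{lem:break} with room to spare, uniformly in $x_0$.

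The sum $\phi+u(\cdot-x_0)$ solves \eqref{E:main} up to the error $\p_x(\phi\,u(\cdot-x_0))$. As $x_0\to\infty$, this tends to zero in every Sobolev norm, uniformly on $[0,t']$. By the energy method, the solution with the datum $\phi+u_0(\cdot-x_0)$ exists on $[0,t']$ for large $x_0$, and its $H^2$ distance from the sum tends to zero. Hence it breaks. Its datum is within $\eps$ of $\phi$ in $H^{s_0}$.\qed

\appendix
\section{Proofs of auxiliary lemmas}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:id}]
Since $\cH^2=-1$ and $\cH\p_x=|D|$,
\[
D_t\cH u=-u+u|D|u-\tfrac12|D|(u^2)=-u+\cC.
\]
This is \eqref{E:f}, and \eqref{E:Z} is its derivative. Write $u[x,x,x,y]=\frac12\p_x^2u[x,y]$. With principal values at infinity, $\cH u=-\frac1\pi\int u[x,y]\,dy$, and so
\[
Q=-\frac1\pi\int u[x,x,y]\,dy,\qquad \p_xQ=-\frac2\pi\int u[x,x,x,y]\,dy.
\]
On the other hand,
\begin{align*}
\p_x\cC&=\frac1\pi\int u[x,y]u[x,x,y]\,dy,\\
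\p_x^2\cC&=\frac1\pi\int\big(u[x,x,y]^2+2u[x,y]u[x,x,x,y]\big)\,dy.
\end{align*}
The integrand in \eqref{E:A0} is $(u[x,y]+P)u[x,x,y]$, so the first formula gives \eqref{E:A0}. In the second we insert
\[
u[x,y]=P+(y-x)u[x,x,y],\qquad (y-x)u[x,x,x,y]=u[x,x,y]-\tfrac12\p_xP.
\]
The result is $\p_x^2\cC=\cB+Q\p_xP-P\p_xQ$, which is \eqref{E:A}.

The imaginary part of \eqref{E:Z} is $D_tQ=-P(1+Q)-\cA$, which gives the equation for $G$. Differentiating \eqref{E:Z} and using \eqref{E:A}, we find that $(D_t+3P+i)\p_xZ=i\cB$, which gives the equation for $\zeta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:break}]
Each dyadic piece of $\cH_d$ is bounded on $L^\infty$, uniformly in $d$. The frequencies outside $[2^{-m},2^m]$ contribute at most $C2^{-m/2}\|u\|_{H^2}$ to $\cH_d\p_xu$. Choosing $m$ suitably, we get
\[
\|\cH_d\p_xu\|_{L^\infty}\le C(1+\|\p_xu\|_{L^\infty})\log(e+\|u\|_{H^2}).
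\]
Splitting at a single frequency gives, in the same way, $\|\cH_du\|_{L^\infty}\le C\|u\|_{L^2}^{2/3}\|\p_xu\|_{L^\infty}^{1/3}$.

Assume that $\nu\|\cH_d\p_xu\|_{L^\infty}\le\mu^2/2$ up to some time. We evaluate $D_t\p_xu=-(\p_xu)^2+\nu\cH_d\p_xu$ at the extrema of $\p_xu$. For almost every $t$ this gives
\[
\mu'\ge\mu^2/2\ge(\sup\p_xu)'.
\]
Hence $\|\p_xu\|_{L^\infty}\le2\mu$ and $\int\mu\,dt\le2\log(\mu/\mu_0)$. Since $\frac d{dt}\|\p_x^2u\|_{L^2}^2\le5\mu\|\p_x^2u\|_{L^2}^2$, the bound on $\|u\|_{H^2}$ follows. Therefore
\[
\nu\|\cH_d\p_xu\|_{L^\infty}\le C\nu_0\mu\big(\log(e+\|u_0\|_{H^2})+5\log(\mu/\mu_0)\big)\le Cc_0\mu^2.
\]
For $c_0$ small, the assumption holds initially and persists. The lifespan is then at most $2/\mu_0$, and $\mu\to\infty$ at its end by the continuation criterion. Finally, $|D_tu|\le C\nu_0\|u_0\|_{L^2}^{2/3}\mu^{1/3}$, and $\int\mu^{1/3}dt\le2\int_1^\infty\mu^{-5/3}d\mu=3$.
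\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:data}]
Initially $Z(a)=\int e^{ia\xi}z(r')\,dr'$, where $\xi=e^{r'/\gamma}$, and $\zeta=\p_aZ$. Since $a\p_ae^{ia\xi}=\gamma\p_{r'}e^{ia\xi}$,
\[
-\frac{a\zeta(a,0)}\gamma=\int e^{ia\xi}z'\,dr'
=z(r)+\int_{r'<r}(e^{ia\xi}-1)z'\,dr'+\int_{r'>r}e^{ia\xi}z'\,dr'.
\]
Note that $|a\xi|=e^{(r'-r)/\gamma}$ and $|z'(r')|+|z''(r')|\lesssim F_{r'}$. In the first integral on the right we use $|e^{ia\xi}-1|\le|a\xi|$. In the second we write $e^{ia\xi}=\gamma(ia\xi)^{-1}\p_{r'}e^{ia\xi}$ and integrate by parts. Both integrals are
\[
\lesssim\gamma F_r+\int e^{-|r'-r|/\gamma}F_{r'}\,dr'\lesssim\gamma F_r.
\]
By the Plancherel theorem, $\|U_0\|_{H^s}^2\le C\gamma\int|z|^2e^{(2s-3)r/\gamma}dr$. If $2s-3\le\gamma$, this is at most $C\sum e^nF_n^2\le C\eps^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:divided}]
If $|y-x|\le|x|/2$, the claim follows from Taylor's theorem. For any $y'\ne0$ we integrate $g''$ from $y'$ to whichever of $\pm x$ has the same sign, and we find that
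\[
|g'(y')-g'(x)|\lesssim\kappa(x)\max(|y'/x|,|x/y'|)^{1/5}.
\]
If $|y-x|>|x|/2$, then $|y-x|\approx|x|+|y|$. Averaging over $y'$ between $x$ and $y$ gives $|g[x,y]-g'(x)|\lesssim\kappa(x)(1+|y/x|)^{1/5}$, and we divide by $|y-x|$.
\end{proof}

\end{document}
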